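# Scalar curvature compactness for warped products over arbitrary bases, and a counterexample to the MinA compactness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tian and Wang proved a compactness theorem for warped products of a circle over the round sphere with nonnegative scalar curvature, bounded volume, and a lower bound on the areas of closed minimal surfaces. We prove compactness for arbitrary base metrics. If the base curvatures are bounded in $L^p$ for some $p>1$, we obtain all the conclusions of the Gromov–Sormani MinA compactness conjecture. For $p=1$ we show that the conjecture is false. It also fails on every closed oriented three-manifold that admits positive scalar curvature.

## 1. Introduction

Write $R$ for scalar curvature, and $\operatorname{MinA}$ for the infimum of the areas of closed embedded minimal surfaces. *VF convergence* means intrinsic flat convergence [SW] in which the volumes converge to the mass of the limit.

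**Conjecture** (Gromov–Sormani; [So, §4], [TW, Conjecture 1.1]). Suppose that closed oriented three-manifolds $(M_j,g_j)$ have uniformly bounded diameter and satisfy
$$R_{g_j}\ge0,\qquad \operatorname{Vol}(g_j)\le V,\qquad \operatorname{MinA}(g_j)\ge A>0. \tag{H}$$
Then a subsequence VF converges to a three-dimensional rectifiable geodesic space. This space has Euclidean tangent cones almost everywhere and nonnegative generalized scalar curvature.

Throughout, $M=S^2\times S^1$ with $S^1=\mathbb R/2\pi\mathbb Z$. The round metric on $S^2$ is $g_S$, and $g_0=g_S+dt^2$ has distance $d_0$. The symbols $\nabla,\Delta,dA$ refer to $g_S$, and a bar denotes the mean over $S^2$.

### Previous results

- Park, Tian and Wang [PTW] proved the conjecture for rotationally symmetric manifolds.
- Tian and Wang [TW] treated $g_j=g_S+f_j^2dt^2$ under (H). They proved subconvergence in every $L^q$, $q<\infty$, to a metric that lies in $W^{1,q}$ for $q<2$. The limit has a positive lower semicontinuous warping function and nonnegative scalar curvature in the sense of Lee–LeFloch [LL]. They did not prove convergence of distances. Sormani, Tian and Yeung [STY] proved VF convergence for the particular example in [STW].
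- Wang and Wang [WW] treated $g_j=f_j^{-2}h_j+f_j^2dt^2$ with $h_j$ rotationally symmetric. They proved a diameter bound, convergence in every $L^q$, and the conjecture in that class.
- Kazaras and Xu [KX1, KX2] introduced *drawstrings*, which shorten a curve while almost preserving a lower scalar curvature bound. For a fixed curve they obtain a MinA bound, which may depend on the curve. Their pulled-string limits are singular at only one point and do not contradict the conjecture. Their examples that shrink distances everywhere come with no MinA bound.

The general conjecture is recorded as open in November 2026 [Ru].

### New results

Our first theorem makes no assumption on the base metrics.

**Theorem A.** Let $g_j=\gamma_j+f_j^2dt^2$ satisfy (H), where the $\gamma_j$ are arbitrary smooth metrics on $S^2$. Then $\operatorname{diam}(g_j)\le D(V,A)$.

After passing to a subsequence and pulling back by diffeomorphisms of $S^2$, we have $\gamma_j=e^{2v_j}g_S$ and $f_j=e^{u_j}$, and there is a limit $g_\infty=e^{2v}g_S+f^2dt^2$, with $f=e^u$, in the following sense. Put $w_j=u_j+v_j$ and $w=u+v$.

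1. $u_j\to u$ weakly in $W^{1,2}$, and $w_j\to w$ in $W^{1,q}$ for all $q<2$.
2. $f_j^{\pm1}\to f^{\pm1}$ and $g_j^{-1}\to g_\infty^{-1}$ in $L^q$ for all $q<\infty$. The tensors $g_j$ and their volume densities converge in $L^q$ for some $q>1$.
3. $1-\Delta w-|\nabla u|^2\ge0$ as a distribution.
4. The distances $d_j$ of $g_j$ converge uniformly to a pseudometric $d$. In particular, the sequence converges in the Gromov–Hausdorff sense.

For smooth metrics $R\,dV=2f(1-\Delta w-|\nabla u|^2)\,dA\,dt$, so (3) expresses nonnegative scalar curvature. The exponent in the last part of (2) is restricted because conformal factors are unbounded at cone points.

**Theorem B.** Suppose in addition that $\sup_j\int|K_{\gamma_j}|^p\,dA_{\gamma_j}<\infty$ for some $p>1$. Then the following hold along a subsequence.

1. $v_j\to v$ uniformly, and $g_j\to g_\infty$ strongly in $W^{1,q}$ for all $q<2$. Moreover $f_j\ge c>0$, and the limits of the ball averages of $f$ define a lower semicontinuous representative $f:S^2\to[c,\infty]$.
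2. $g_\infty$ has nonnegative Lee–LeFloch scalar curvature, interpreted as in [TW], and the total scalar curvatures converge.
3. $d$ is the length metric of $g_\infty$, and $(M,d)$ is a rectifiable geodesic space homeomorphic to $M$. The sequence converges to it in the measured Gromov–Hausdorff and VF senses.
4. The tangent cone of $(M,d)$ is Euclidean $\mathbb R^3$ at every point outside the null set $\{f=\infty\}\times S^1$.

If $\gamma_j=g_S$, the diffeomorphisms are Möbius maps with bounded derivatives. They subconverge smoothly and can be omitted. Thus Theorem B contains the compactness theorems of [TW] and proves the full conjecture in their class.

The next theorem shows that the condition $p>1$ is sharp.

**Theorem C.** The conjecture is false.

1. Let $(N,g)$ be a closed connected oriented three-manifold, scaled so that $\sec\le1$ and $\operatorname{inj}\ge\pi$. There are smooth metrics $g_j$ on $N$ with
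$$R_{g_j}\ge R_g-\tfrac1j,\quad \operatorname{MinA}(g_j)\ge4\pi-\tfrac1j,\quad \operatorname{Vol}(g_j)\to\operatorname{Vol}(g),\quad \operatorname{diam}(g_j)\to0 .$$
No subsequence VF converges.
2. There are warped products $g_j=\gamma_j+f_j^2dt^2$ on $M$ with
$$R_{g_j}\ge2-\tfrac1j,\quad \operatorname{MinA}(g_j)\ge4\pi-\tfrac1j,\quad \operatorname{Vol}(g_j)\to8\pi^2,\quad \int|K_{\gamma_j}-1|\,dA_{\gamma_j}\to0,$$
and with either one of the following behaviours.
   - **(a)** The Gromov–Hausdorff limit is $(S^2,g_S)$, and no subsequence VF converges.
   - **(b)** For any prescribed $L\in(0,\frac12]$, we have $e^{-3L}g_0\le g_j\le e^{3L}g_0$, and the sequence VF converges to a Finsler manifold that has no Euclidean tangent cone at any point.

For the round $S^3$, part (1) gives $R\ge6-o(1)$ and $\operatorname{MinA}\ge4\pi-o(1)$. It therefore also disproves the Marques–Neves sphere stability conjecture [So, Conjecture 9.1].

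## 2. Proof of Theorem A

Consider one metric $g=\gamma+e^{2u}dt^2$ satisfying (H). Following [KX1], put $h=e^{2u}\gamma$ and uniformize, so that $\gamma=e^{2v}g_S$ and $h=e^{2w}g_S$. The formula $R_g=2K_\gamma-2\Delta_\gamma f/f$ becomes
$$R_g=2e^{-2v}(1-\Delta w-|\nabla u|^2)=2e^{2u}\big(K_h-|du|_h^2\big). \tag{2.1}$$
The slices $S^2\times\{t\}$ are totally geodesic. Hence (H) gives
$$K_h\ge|du|_h^2,\qquad \int e^{-u}dA_h\le \frac V{2\pi},\qquad \int e^{-2u}dA_h\ge A. \tag{2.2}$$

The following lemma replaces the integral ratio estimate that [WW] prove under rotational symmetry.

**Lemma 2.1.** If $K_h\ge|du|_h^2$ on $S^2$, then, with a universal constant $C$,
$$\iint e^{2|u(x)-u(y)|}\,dA_h(x)\,dA_h(y)\le C\operatorname{Area}(h)^2 .$$

*Proof.* Let $J,U$ be smooth on $[0,1]$, with $J>0$ on $(0,1)$ and $J''+U'^2J\le0$. Put $m=J'/J$. Since $J$ is concave,
$$U'^2\le-m'-m^2,\qquad -\tfrac1{1-r}\le m\le\tfrac1r,\qquad J\le2J(\tfrac12)\le8\int_{1/2}^1J .$$
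For $r\le\frac12$ we get $\int_{r/2}^rU'^2\le3/r$, and therefore
$$\operatorname{osc}_{[r/2,r]}U\le2. \tag{2.3}$$
On $(0,\frac12]$ put $n=m+3\ge1$. Then
$$2|U'|\le n+\frac{U'^2}n\le\frac{n^2-m^2-n'}{n}\le 6-\frac{n'}n .$$
Integration gives $e^{2|U(r)-U(1/2)|}J\le e^3nJ=e^3(J'+3J)$. Integrating again, and arguing symmetrically on $[\frac12,1)$, we find
$$\int_0^1e^{2|U-U(1/2)|}J\le C\int_{1/2}^1J .$$
Together with (2.3), this implies, for every constant $c$,
$$\int_0^1e^{2|U(r)-c|}J\,dr\le C\int_0^1e^{2|U(r/2)-c|}J\,dr,\qquad \int_0^1e^{2|U(r)-U(r/2)|}J\,dr\le C\int_0^1J\,dr. \tag{2.4}$$

These statements are invariant under rescaling the interval. They apply along each ray of geodesic polar coordinates, up to its cut point, with $U=u$ and $J$ the area density, because $J''=-K_hJ$.

Almost every pair $(x,y)$ has a unique midpoint $z$. Apply the first inequality in (2.4) in polar coordinates about $x$, with $c=u(x)$. Then apply the second in polar coordinates about $y$. This gives
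$$\iint e^{2|u(y)-u(x)|}\le C\iint e^{2|u(z)-u(x)|}\le C\operatorname{Area}(h)^2.\qquad∎$$

**Lemma 2.2.** There are $c,C>0$, depending only on $V$ and $A$, such that $c\le\operatorname{Area}(h)\le C$, and such that every smooth domain $\Omega$ satisfies
$$\operatorname{length}_h(\partial\Omega)^2\ge c\min\{\operatorname{Area}_h(\Omega),\operatorname{Area}_h(S^2\setminus\Omega)\}. \tag{2.5}$$

*Proof.* Let $a=\operatorname{Area}(h)$. Lemma 2.1 and (2.2) give $\int e^{2u}dA_h\le Ca^2/A$. Hölder's inequality gives $a^3\le(\int e^{-u}dA_h)^2\int e^{2u}dA_h$. Hence $a\le CV^2/A$.

The metric $h_\varepsilon=e^{2(1-\varepsilon)w}g_S$ has positive curvature. By the solution of the Weyl problem [Ni], it is the metric of a smooth strictly convex surface in $\mathbb R^3$. Let $xy$ be a longest chord of this surface, of length $D$. Every plane section has length at most $\pi D$, so $\operatorname{diam}(h_\varepsilon)\le\pi D/2$.

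Let $\ell$ be the greatest length of a section perpendicular to $xy$. The double cone over that section with vertices $x,y$ is convex and is enclosed by the surface. So $\ell D/2\le\operatorname{Area}(h_\varepsilon)$. It follows that
$$\ell^2\le2\pi\operatorname{Area}(h_\varepsilon),\qquad \ell\operatorname{diam}(h_\varepsilon)\le\pi\operatorname{Area}(h_\varepsilon).$$

The products of the perpendicular sections with $S^1$ sweep out $(M,g)$. The area of each such torus is $2\pi$ times the $h$-length of the section. As in [TW], the min-max theorem [Pi] provides a closed embedded minimal surface whose area is at most the largest area in the sweepout. Thus $A\le2\pi(1+o(1))\ell$ as $\varepsilon\to0$. This bounds $a$ below and $\operatorname{diam}(h)$ above.

Finally, a closed surface with $K\ge0$ satisfies (2.5) with a constant depending only on a lower area bound and an upper diameter bound [Cr]. ∎

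We now prove Theorem A, passing to subsequences freely.

**Step 1: the gauge.** The measures $\mu_j=(1-\Delta w_j)\,dA=K_{h_j}dA_{h_j}$ are nonnegative, smooth, and have mass $4\pi$. By Hersch's lemma [He], after a Möbius transformation each has centre of mass $0\in\mathbb R^3$. Let $\mu_j\to\mu$ weakly. Put
$$G(x,y)=\frac1{2\pi}\log\frac2{|x-y|}\ge0,\qquad G\mu=\int G(\cdot,y)\,d\mu(y).$$
Then $-\Delta G(\cdot,y)=\delta_y-\frac1{4\pi}$, so $w_j-\bar w_j=G\mu_j-c_0$ with $c_0$ universal. For $q<2$ the map $y\mapsto G(\cdot,y)$ is continuous into $W^{1,q}$. Hence $G\mu_j\to G\mu$ in $W^{1,q}$, and we may assume convergence almost everywhere.

We use the argument of Brezis and Merle [BM]. Suppose $\mu(\{x_0\})<2\pi\beta$. Then some ball about $x_0$ has $\mu_j$-mass at most $2\pi\beta$ for large $j$. On the ball of half the radius, Jensen's inequality gives
$$e^{G\mu_j(x)}\le C\int|x-y|^{-\beta}\,d\nu_j(y) \tag{2.6}$$
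for certain probability measures $\nu_j$.

**Step 2: every atom of $\mu$ has mass less than $2\pi$.** Otherwise the centre of mass condition forces $\mu=2\pi(\delta_x+\delta_{-x})$ for some $x$. Then $e^{2G\mu}=4/\sin^2r$, where $r$ is the round distance from $x$.

By Fatou's lemma, the areas of the two hemispheres about $\pm x$ in the metric $e^{2G\mu_j}g_S$ both tend to infinity. By (2.6) with $\beta=\frac12$, the length of their common boundary stays bounded. This contradicts the scale-invariant inequality (2.5).

Finitely many balls on which (2.6) holds with $\beta<1$ therefore cover $S^2$. So $e^{w_j-\bar w_j}$ is bounded in $L^s$ for some $s>2$. It is also bounded below by $e^{-c_0}$. The area bounds of Lemma 2.2 now show that $\bar w_j$ is bounded.

**Step 3: the warping functions.** By (2.1), $\int|\nabla u_j|^2\le4\pi$. As in [TW], we use the Moser–Trudinger inequality [On]
$$\int e^{\phi-\bar\phi}\,dA\le4\pi\exp\Big(\frac1{16\pi}\int|\nabla\phi|^2dA\Big).$$
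It bounds $e^{\pm(u_j-\bar u_j)}$ in every $L^q$. By (2.2) and the inequalities of Hölder and Jensen,
$$A\le\int e^{2w_j-2u_j}dA\le Ce^{-2\bar u_j},\qquad \frac V{2\pi}\ge4\pi e^{2\bar w_j-\bar u_j}.$$
So $\bar u_j$ is bounded, and (1) follows.

The functions $e^{\pm u_j}$ and $e^{-v_j}$ are now bounded in every $L^q$. After decreasing $s>2$, the functions $e^{v_j}$ are bounded in $L^s$. These bounds and almost everywhere convergence give (2). Statement (3) follows from the weak lower semicontinuity of $\int\phi|\nabla u|^2$ for $\phi\ge0$.

**Step 4: distances.** Put $\alpha=1-2/s$. Since $|\nabla d_{\gamma_j}(x,\cdot)|\le e^{v_j}$, Morrey's inequality gives $d_{\gamma_j}\le Cd_{g_S}^\alpha$.

Every round ball $B(x,\tau)$ contains a point where $f_j\le C\tau^{-2/s}$. Travelling along the fibre over that point gives $d_j((x,t),(x,t+\tau))\le C\tau^\alpha$. Thus $d_j\le Cd_0^\alpha$, and the Arzelà–Ascoli theorem gives (4).

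We have shown that every sequence of warped products satisfying (H) has a subsequence of bounded diameter. This gives the bound $D(V,A)$. ∎

## 3. Proof of Theorem B

**The tensors.** Write $K_j=K_{\gamma_j}$. Then
$$1-\Delta v_j=K_je^{2v_j}=(K_je^{2v_j/p})\,e^{2v_j(1-1/p)} .$$
Since $\frac1p+\frac2s(1-\frac1p)<1$, this is bounded in $L^{p_1}$ for some $p_1>1$. The means $\bar v_j$ are bounded, so $v_j$ is bounded in $W^{2,p_1}$. Hence $v_j\to v$ in $W^{1,p_2}$ for some $p_2>2$, and uniformly.

It follows that $f_j=e^{w_j-v_j}\ge c>0$, and that $u_j\to u$ in $W^{1,q}$ for $q<2$. Since $f_j$ converges in every $L^q$, also $g_j\to g_\infty$ in $W^{1,q}$ for $q<2$.

**Scalar curvature.** The Lee–LeFloch decomposition $R=\operatorname{div}_{g_0}\mathcal V+\mathcal F$ has
$$\mathcal V^k=g^{ij}g^{kl}(\nabla^{g_0}_jg_{il}-\nabla^{g_0}_lg_{ij}).$$
For our metrics this formula and (2.1) give
$$\mathcal V=-2e^{-2v}\nabla w,\qquad \mathcal F=2e^{-2v}(1-|\nabla u|^2-2\nabla v\cdot\nabla w).$$
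The pairing with a test function $\phi$ is the integral of $-\mathcal V\cdot\nabla(\phi e^{2v+u})+\mathcal F\phi e^{2v+u}$. As in [TW], we add the two terms before integrating, and obtain
$$\langle R_g,\phi\rangle=2\int_M f\,(\nabla w\cdot\nabla\phi+\phi+\phi\,\nabla u\cdot\nabla v)\,dA\,dt .$$
Because $p_2>2$, the integrands for $g_j$ converge in $L^1$ to the integrand for $g_\infty$. This proves (2).

**The representative of $f$.** We have $\Delta f_j\le b_j:=K_je^{2v_j}f_j$, and $b_j$ is bounded in some $L^q$ with $q>1$. The measures $\sigma_j=(b_j-\Delta f_j)\,dA$ are nonnegative and have bounded mass. Green's formula gives
$$f_j=k_j+G\sigma_j,\qquad k_j=\bar f_j-G(b_j\,dA).$$
Along a subsequence, $k_j\to k$ uniformly and $\sigma_j\to\sigma$ weakly. We choose the lower semicontinuous representative $f=k+G\sigma$.

Since $\Delta G(\cdot,y)\le\frac1{4\pi}$, we have, uniformly in $x$,
$$\operatorname{avg}_{B(x,\tau)}f\le f(x)+o(1)\qquad(\tau\to0). \tag{3.1}$$
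In particular $f\ge c$ everywhere. Lower semicontinuity and (3.1) show that the ball averages tend to $f(x)$ at every point. This completes (1). They also give
$$\operatorname{avg}_{B(x,\tau)}|f-f(x)|\to0\quad\text{whenever }f(x)<\infty. \tag{3.2}$$

The continuous functions $f^{(n)}=\max\{c,\ k+\int\min(G(\cdot,y),n)\,d\sigma(y)\}$ increase to $f$. For fixed $n$ we have $f_j\ge f^{(n)}-o(1)$ uniformly. Putting $g^{(n)}=e^{2v}g_S+(f^{(n)})^2dt^2$, we conclude that
$$d\ge d_{g^{(n)}}\ge c'd_0. \tag{3.3}$$
Since also $d\le Cd_0^\alpha$, $d$ is a metric inducing the topology of $M$. It is geodesic, because midpoints pass to the limit.

**Identification of $d$.** For a Lipschitz curve $\eta=(x(\cdot),t(\cdot))$, let $\ell_\infty(\eta)$ be its $g_\infty$-length, with the convention $\infty\cdot0=0$. By (3.3) and monotone convergence, a minimizing $d$-geodesic from $z$ to $z'$ has $\ell_\infty\le d(z,z')$.

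Conversely, let $\eta$ join $z$ to $z'$, with $\ell_\infty(\eta)<\infty$. Choose $O$ at random, with respect to Haar measure, among the rotations of $S^2$ through angles at most $\tau$. For each $x$, the law of $Ox$ has density at most $C\tau^{-2}$ and is supported in $\overline B(x,\tau)$.

Since $f_j\to f$ in $L^1$ and $v_j\to v$ uniformly, the expected $g_j$-length of $O\eta$ tends to $\mathbb E\,\ell_\infty(O\eta)$. Therefore
$$\mathbb E\,d(Oz,Oz')\le\mathbb E\,\ell_\infty(O\eta).$$
As $\tau\to0$, we have $\int\mathbb E|f(Ox)-f(x)|\,|t'|\to0$ by (3.2) and dominated convergence. The dominating function $C(1+f(x))|t'|$ comes from (3.1). Hence $d(z,z')\le\ell_\infty(\eta)$, so $d$ is the length metric of $g_\infty$.

The distances converge uniformly and the volume densities converge in $L^1$. This gives measured Gromov–Hausdorff convergence.

**VF convergence.** Embed $(M,d_j)$ and $(M,d)$ isometrically in the Banach space $C(M)$ by $\Phi_j(z)=d_j(z,\cdot)$ and $\Phi(z)=d(z,\cdot)$. Since $\Phi_j\to\Phi$ uniformly, the cycles $T_j=\Phi_{j\#}[M]$ lie in one compact set. Their masses are bounded.

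By the compactness and closure theorems of [AK], a subsequence converges weakly to an integral cycle $T$. Lower semicontinuity of mass gives $\|T\|\le\Phi_\#dV_{g_\infty}$. In a Banach space, weak convergence of integral cycles of bounded mass implies flat convergence [We].

Regard $M$ as a submanifold of $\mathbb R^5$. Its coordinate functions $\pi^i$ are $\Lambda$-Lipschitz for all $d_j$ and for $d$, with a single constant $\Lambda$. Define a Lipschitz map $\Pi:C(M)\to\mathbb R^5$ by
$$\Pi^i(\xi)=\min_z\big(\pi^i(z)+\Lambda\xi(z)\big).$$
Both $\Pi\circ\Phi_j$ and $\Pi\circ\Phi$ equal the inclusion of $M$. Hence $\Pi_\#T=[M]$.

View $T$ as a current on $(M,d)$. For every smooth metric $g'\le g^{(n)}$, the identity $(M,d)\to(M,g')$ is 1-Lipschitz and sends $T$ to $[M]$. So $\|T\|\ge dV_{g'}$. Taking the supremum over $g'$ and $n$ gives $\|T\|=dV_{g_\infty}$.

Let $\gamma=e^{2v}g_S$. The $d$-ball of radius $\tau$ about $(x,t)$ contains every $(y,t')$ with $d_\gamma(x,y)<\tau/2$ and $f(y)|t-t'|<\tau/2$. For small $\tau$, its volume is therefore at least a fixed multiple of $\tau^3$. So $\|T\|$ has positive lower density everywhere, and the limiting integral current space is all of $(M,d)$. In particular $(M,d)$ is rectifiable. This proves (3).

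**Tangent cones.** Fix $z=(x,t)$ with $f(x)<\infty$. Use product coordinates centred at $z$, and let $\|\cdot\|$ be the constant Euclidean norm given by $g_\infty(z)$. Suppose $\|z_1\|,\|z_2\|\le\tau$.

Translate the segment $z_1z_2$ horizontally by vectors of length at most $\varepsilon\tau$, reconnect the endpoints horizontally, and average the lengths. This gives
$$d(z_1,z_2)\le\|z_1-z_2\|+C\varepsilon\tau+o(\tau)+C\varepsilon^{-2}\tau\operatorname{avg}_{B(x,C\tau)}|f-f(x)| .$$
By (3.2), $d(z_1,z_2)\le\|z_1-z_2\|+o(\tau)$ uniformly.

By (3.3), a minimizing curve from $z_1$ to $z_2$ stays within coordinate distance $C\tau$ of $z$. There $g_\infty\ge(1-o(1))g_\infty(z)$ by lower semicontinuity. Hence $d(z_1,z_2)=\|z_1-z_2\|+o(\tau)$ uniformly. Together with (3.3), this proves (4). ∎

## 4. Drawstrings with a MinA bound independent of the curve

**Proposition 4.1.** Let $(N,g)$ be a closed oriented three-manifold with $\sec\le1$ and $\operatorname{inj}\ge\pi$. Let $\Gamma$ be a finite disjoint union of smooth embedded circles, let $r=d_g(\cdot,\Gamma)$, and let $L>0$. There are smooth metrics $g_\delta$ with the following properties as $\delta\to0$, where $b=e^{-1/\delta}$.

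1. $e^{-3L}g\le g_\delta\le e^{3L}g$, $\ g_\delta=e^{-2L}g$ on $T\Gamma$, and $\sup_{r\ge b}|g_\delta-g|\to0$.
2. $R_{g_\delta}\ge R_g-o(1)$.
3. Every closed immersed minimal surface in $(N,g_\delta)$ has area at least $4\pi-o(1)$.
4. If $(N,g)=(M,g_0)$ and $\Gamma$ is a union of fibres, then $g_\delta$ is a warped product whose base satisfies $\int|K_{\gamma_\delta}-1|\,dA_{\gamma_\delta}\to0$.

The model metric below, and the existence of drawstrings satisfying (2), are due to Kazaras and Xu. The new point is (3), whose constant does not depend on $\Gamma$ or $L$. We prove it by correcting the monotonicity formula with a small radial vector field. The divergence of this field absorbs all the large error terms near $\Gamma$.

### Construction

Use Fermi coordinates $(x_1,x_2,t)$ about $\Gamma$, with $t$ arclength and $(r,\theta)$ polar coordinates for $x$. Write $g=g_E+E$, where $g_E=|dx|^2+dt^2$. The tensor $E$ is smooth and $|E|\le Cr$. By the Gauss lemma, $E(\partial_r,\cdot)=0$.

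Norms and derivatives $\partial$ refer to the Cartesian coordinates $(x_1,x_2,t)$. We first fix a small radius $r_0$ and then let $\delta\to0$. Constants $C$ depend on $g,\Gamma,L$, but not on $r_0$ or $\delta$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$a=b^2,\qquad u=-L\chi\big(\delta\log\tfrac1r\big),\qquad \zeta=1-\chi(r/r_0),\qquad \lambda=\frac\delta{r+a}.$$
Then $u=-L$ for $r\le a$, and $u=0$ for $r\ge b$. Moreover
$$r|u'|\le C\delta,\qquad r|(ru')'|\le C\delta^2,\qquad \int ru'^2\,dr\le C\delta. \tag{4.1}$$
Define
$$m=\delta(r^2+a^2)^{-3/4},\quad k=u'^2+m,\quad \beta(r)=\int_0^r\Big(1-\frac sr\Big)s\,k(s)\,ds,\quad \rho=r(1-\zeta\beta).$$
Then $(r\beta)''=rk$, and $\beta$ is $r^2$ times a smooth even function. Considering $r\le a$ and $r\ge a$ separately, we find
$$\beta+r|\beta'|+r^2|\beta''|\le C\Big(r^2k+\int_0^rs\,k\,ds\Big)\le Cr\lambda\le C\delta. \tag{4.2}$$
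Now set
$$\hat g=e^{-2u}(dr^2+\rho^2d\theta^2)+e^{2u}dt^2,\qquad Q=\hat g-g_E,\qquad g_\delta=g+Q=\hat g+E.$$
With $\eta=(1-\zeta\beta)^2-1$, we can write
$$\hat g=e^{-2u}\big(|dx|^2+\eta\,(r\,d\theta)^2\big)+e^{2u}dt^2. \tag{4.3}$$
So $Q$ is smooth across $\Gamma$ and supported in $\{r\le2r_0\}$. By (4.1) and (4.2), for small $\delta$,
$$|Q|\le C(\delta+\mathbf 1_{\{r<b\}})\le C\lambda,\qquad |\partial Q|+r|\partial^2Q|\le C\lambda. \tag{4.4}$$
The eigenvalues of $\hat g$ relative to $g_E$ lie in $[e^{-2L},e^{2L}]$. Hence (1) holds when $r_0$ is small.

### Curvature

Scalar curvature is linear in the second derivatives of the metric and quadratic in the first, with coefficients that depend smoothly on the metric. For $0\le\sigma,\tau\le1$, the metrics $g_E+\sigma Q+\tau E$ are uniformly equivalent to $g_E$. Integrate $\partial_\sigma\partial_\tau R(g_E+\sigma Q+\tau E)$ over the unit square, using $|E|\le Cr$ and $|\partial E|+|\partial^2E|\le C$. This gives
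$$|R_{g_\delta}-R_g-R_{\hat g}|\le C\big(|Q|+|\partial Q|+r|\partial Q|^2+r|\partial^2Q|\big)\le C\lambda\le C(r+a)^{1/2}m. \tag{4.5}$$
For $r\le r_0$, formula (2.1) gives
$$R_{\hat g}=2e^{2u}\Big(-\frac{\rho''}\rho-u'^2\Big)=2e^{2u}\Big(\frac k{1-\beta}-u'^2\Big)\ge2e^{-2L}m .$$
So $R_{g_\delta}\ge R_g$ on $\{r\le r_0\}$ when $r_0$ is small. On $\{r\ge r_0\}$ we have $Q\to0$ in $C^2$. This proves (2).

In the setting of (4), $E=(\sin^2r-r^2)\,d\theta^2$. Thus $g_\delta=\gamma_\delta+e^{2u}dt^2$, where $\gamma_\delta=\hat\gamma+E$ and $\hat\gamma=e^{-2u}(dr^2+\rho^2d\theta^2)$. The proof of (4.5) gives $|K_{\gamma_\delta}-1-K_{\hat\gamma}|\le C\lambda$. For $r\le r_0$, (4.1) and (4.2) give
$$|K_{\hat\gamma}|=e^{2u}\Big|-\frac{\rho''}\rho+u''+\frac{\rho'}\rho u'\Big|\le Cm+C\delta^2r^{-2}\mathbf 1_{\{a\le r\le b\}}.$$
Each of these bounds has integral $O(\delta)$ against $r\,dr$. This proves (4).

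### The correcting vector field

For a tangent 2-plane $P$, let $\operatorname{tr}_P$ be the trace over $P$ with respect to $g_\delta$. Let $\operatorname{div}_PX=\frac12\operatorname{tr}_P\mathcal L_Xg_\delta$, and write $\operatorname{div}^g_P$ for the same operator formed with $g$.

**Lemma 4.2.** The following hold for small $r_0$ and $\delta$.

**(a)** No closed immersed $g_\delta$-minimal surface is contained in $\{r\le3r_0\}$.

**(b)** There are smooth vector fields $Y_\delta$, supported in $\{r\le2r_0\}$, such that for each fixed $B$,
$$\operatorname{div}_P(X+Y_\delta)\ge\operatorname{div}_P^gX-o(1).$$
The error is uniform over all planes $P$ and all fields $X$ with $\|X\|_{C^1(\{r\le2r_0\})}\le B$.

*Proof.* By continuity it suffices to prove the pointwise inequalities where $r>0$. Put
$$\omega_1=e^{-u}dr,\qquad\omega_2=e^{-u}\rho\,d\theta,\qquad\omega_3=e^udt,\qquad p_i=\operatorname{tr}_P\omega_i^2 .$$
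If $\nu$ is a $\hat g$-unit normal to $P$, then $p_i=1-\omega_i(\nu)^2+O(r)$. Hence
$$0\le p_i\le2,\qquad p_1+p_2\ge\tfrac12,\qquad|p_1-p_3|\le p_2+Cr. \tag{4.6}$$

For a function $\psi(r)\ge0$,
$$\tfrac12\mathcal L_{\psi\partial_r}\hat g=\psi'\omega_1^2+\psi\Big(\frac{\rho'}\rho-u'\Big)\omega_2^2+\psi u'(\omega_3^2-\omega_1^2).$$
Since $E(\partial_r,\cdot)=0$, we have $\mathcal L_{\psi\partial_r}E=\psi\mathcal L_{\partial_r}E=O(\psi)$. Also $r\rho'/\rho=1+O(\delta)$ and $r|u'|\le C\delta$. Therefore (4.6) gives
$$\operatorname{div}_P(\psi\partial_r)\ge\psi'p_1+\frac{\psi}{2r}p_2-C\psi. \tag{4.7}$$

For $\psi=r$, the right side is at least $\frac14-Cr$, which is positive on $\{r\le3r_0\}$. The tangential divergence of a smooth field integrates to zero over a closed minimal surface. This proves (a).

For (b), differentiate (4.3):
$$\partial_iQ=2\,\partial_iu\,(\omega_3^2-\omega_1^2-\omega_2^2)+e^{-2u}\partial_i\big(\eta\,(r\,d\theta)^2\big).$$
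By (4.2), the last term is the symmetric product of $\omega_2$ with a one-form of size $O(\lambda)$. So (4.6) gives $|\operatorname{tr}_P\partial_iQ|\le C(\lambda\sqrt{p_2}+\delta)$.

We have $\mathcal L_XQ=X^i\partial_iQ+O(B|Q|)$. The traces of $\mathcal L_Xg$ over $P$ with respect to $g$ and $g_\delta$ also differ by $O(B|Q|)$. Hence
$$|\operatorname{div}_PX-\operatorname{div}_P^gX|\le CB\big(\lambda\sqrt{p_2}+\mathbf 1_{\{r<b\}}+\delta\big). \tag{4.8}$$

Choose
$$\psi=\delta^{3/4}\sqrt{\log(1+r^2/a^2)},\qquad Y_\delta=\zeta\psi\,\partial_r .$$
This field is smooth, because $\psi/r$ is a smooth function of $r^2$. We have
$$\psi\le C\delta^{1/4},\qquad \frac{\psi\psi'}r=\frac{\delta^{3/2}}{r^2+a^2}\ge\delta^{-1/2}\lambda^2,\qquad 0<\psi'\le\frac\psi r. \tag{4.9}$$
The last inequality follows from $\log(1+y)\ge y/(1+y)$. Furthermore, $\psi'\ge\delta^{3/4}/(2a)$ on $[0,a]$, and $\psi'\ge\delta^{5/4}/(Cb)$ on $[a,b]$. Thus $\inf_{[0,b]}\psi'\to\infty$.

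Put $S=\psi'+\psi p_2/r$. By (4.6), (4.7) and (4.9),
$$\operatorname{div}_P(\psi\partial_r)\ge\tfrac18S-o(1),\qquad\lambda\sqrt{p_2}\le\delta^{1/4}S,\qquad\mathbf 1_{\{r<b\}}\le o(1)\,S .$$
So on $\{r\le r_0\}$, the term $S/8$ absorbs the error (4.8) up to $o(1)$. On $\{r\ge r_0\}$, both $Y_\delta$ and $Q$ tend to zero in $C^1$. This proves (b). ∎

### Proof of Proposition 4.1(3)

Fix $\varepsilon>0$. Choose a smooth function $H$ on $[0,2]$ that vanishes near $0$ and satisfies $0\le H'\le1$ and $H(2)\ge2-\varepsilon$.

Let $\Sigma$ be a closed immersed $g_\delta$-minimal surface. By Lemma 4.2(a), it passes through a point $y$ with $r(y)>3r_0$. Put $s=d_g(y,\cdot)$, and define
$$X=\phi(s)\nabla^gs,\qquad\phi(s)=\frac{H(1+\cos s)}{\sin s}\quad(0<s<\pi),$$
with $X=0$ where $s\ge\pi$. This field is smooth away from $y$. Its $C^1$ norm on $\{r\le2r_0\}$ is bounded independently of $y$ and $\delta$.

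Let $\sigma\in[0,1]$ be the squared $g$-norm of $ds|_P$. Hessian comparison gives
$$\operatorname{div}_P^gX\ge\sigma\phi'+(2-\sigma)\phi\cot s .$$
The right side is affine in $\sigma$. At $\sigma=1$ it equals $-H'\ge-1$. At $\sigma=0$ it is nonnegative if $\cos s\ge0$. If $\cos s<0$, it is at least $2\cos s/(1-\cos s)\ge-1$, because $H(x)\le x$. Hence $\operatorname{div}_P^gX\ge-1$, and Lemma 4.2(b) gives
$$\operatorname{div}_P(X+Y_\delta)\ge-1-o(1).$$

Near $y$ we have $g_\delta=g$, $Y_\delta=0$ and $\phi\sim H(2)/s$. Remove small discs from $\Sigma$ about the preimages of $y$, apply the first variation formula, and shrink the discs. Each disc contributes the boundary term $-2\pi H(2)$. Therefore
$$(1+o(1))\operatorname{Area}_{g_\delta}(\Sigma)\ge2\pi(2-\varepsilon),$$
uniformly in $\Sigma$. Since $\varepsilon$ is arbitrary, (3) follows. ∎

## 5. Proof of Theorem C

Dense families of shortcuts appear, without a MinA bound, in [LNN, KX2]. Non-Riemannian limits of warped products appear, without a curvature bound, in [AS].

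We use two known facts about closed oriented Riemannian three-manifolds.

- If the volumes are bounded and the sequence has a compact Gromov–Hausdorff limit of Hausdorff dimension less than three, then its intrinsic flat limit is the zero space [SW, Corollary 3.21].
- If uniformly bi-Lipschitz distances on a fixed manifold converge uniformly, then the manifolds converge in the intrinsic flat sense to that manifold with the limit distance and its fundamental current [HLS, Appendix].

Note also that Proposition 4.1(1) implies $\operatorname{Vol}(g_\delta)\to\operatorname{Vol}(g)$.

**Part (1).** Choose an embedded circle $\Gamma_j$ that is $1/j$-dense in $(N,g)$. Choose $L_j>0$ with $e^{-L_j}\operatorname{length}_g(\Gamma_j)\le1/j$, and apply Proposition 4.1.

A shortest $g$-geodesic from any point to $\Gamma_j$ spends $g$-length at most $b$ in $\{r<b\}$. Its $g_\delta$-length is therefore at most $1/j+o(1)$. Hence $\operatorname{diam}(g_\delta)\le3/j+o(1)$.

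Taking $\delta=\delta_j$ sufficiently small gives all four stated properties. The Gromov–Hausdorff limit is a point, so the intrinsic flat limit is zero. The volumes tend to $\operatorname{Vol}(g)>0$, so no subsequence VF converges. If $R_g>0$, the metrics satisfy every hypothesis of the conjecture for large $j$.

**Part (2).** Let $Z_j\subset S^2$ be a finite $1/j$-dense set. Apply Proposition 4.1 to $(M,g_0)$ with $\Gamma=Z_j\times S^1$. Define
$$F_L(\xi,\tau)=\min_{\sigma\in\mathbb R}\Big(\sqrt{|\xi|^2+\sigma^2}+e^{-L}|\tau-\sigma|\Big).$$
This is a Finsler norm on $TS^2\oplus\mathbb R$. Its distance is
$$d_L\big((x,t),(x',t')\big)=F_L\big(d_{g_S}(x,x'),\,d_{S^1}(t,t')\big).$$
We claim that, for fixed $j$ and $L$, uniformly as $\delta\to0$,
$$d_L-o(1)\le d_{g_\delta}\le d_L+2/j+o(1). \tag{5.1}$$

For the upper bound, a base geodesic can be diverted around the discs $\{r<b\}$ at cost $O(b)$, after moving its endpoints out of them if necessary. Lifting the diverted path with constant slope shows that $d_{g_\delta}\le d_0+o(1)$. Now travel to a nearest fibre of $\Gamma$, move along it through the optimal parameter distance $|\tau-\sigma|$, and continue to the target. This gives the upper bound.

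For the lower bound, define $\Psi:S^2\to S^2$ on each disc $\{r\le r_0\}$ by
$$(r,\theta)\mapsto\Big(\frac{r_0\,(r-b)_+}{r_0-b},\ \theta\Big),$$
and let it be the identity elsewhere. It is $(1+o(1))$-Lipschitz and moves points by at most $b$.

Where $r<b$, the differential of $\Psi\times\mathrm{id}$ sends $(\xi,\tau)$ to $(0,\tau)$, and
$$F_L(0,\tau)=e^{-L}|\tau|\le|(\xi,\tau)|_{g_\delta}.$$
Elsewhere $F_L\le|\cdot|_{g_0}\le(1+o(1))|\cdot|_{g_\delta}$. So $\Psi\times\mathrm{id}:(M,g_\delta)\to(M,d_L)$ is $(1+o(1))$-Lipschitz. This proves (5.1).

In both cases below, choose $\delta_j$ so small that the errors in (5.1), in the volume, and in Proposition 4.1 are at most $1/j$.

*Case (a).* Take $L=j$. Then $d_j$ converges uniformly to the pseudometric $d_{g_S}(x,x')$. The Gromov–Hausdorff limit is $S^2$, so the intrinsic flat limit is zero, while the volumes tend to $8\pi^2$.

*Case (b).* Fix $L\in(0,\frac12]$. By (5.1) and the bi-Lipschitz bounds, the sequence converges to $(M,d_L)$ in the Gromov–Hausdorff and intrinsic flat senses.

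Every tangent cone of the limit is $(\mathbb R^3,F_L)$. Its unit ball is the convex hull of the Euclidean unit ball and the two points $(0,0,\pm e^L)$. The boundary of this body contains line segments, so the cone is not Euclidean.

It remains to compute the mass of the limit. Since $d_L\le d_0$, the mass is at most $8\pi^2$. At any point, choose $g_0$-orthonormal covectors $l_1,l_2,l_3$ with $l_i(\partial_t)=1/\sqrt3$. Since $1/\sqrt3\le e^{-L}$, we have $|l_i|\le F_L$.

On small neighbourhoods of the point, coordinates with these differentials are therefore $(1+o(1))$-Lipschitz for $d_L$, and their Jacobian with respect to $g_0$ is $1+o(1)$. By the definition of mass [AK], the mass measure is at least $dV_{g_0}$. So the mass equals $8\pi^2$, and the convergence is volume preserving. ∎
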